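# Meyer's inequalities without the diffusion hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Meyer's Riesz transform inequalities for every trace-symmetric Markov semigroup that has a carré du champ and satisfies the Bakry–Émery condition $\Gamma_2\ge -K\Gamma$. The semigroup may act on a measure space or on any semifinite von Neumann algebra. The inequalities hold in both directions for all $1<p<\infty$, with constants depending only on $p$. No chain rule, dilation or group structure is assumed. Half of the result needs no curvature: the Riesz transform is always of weak type $(1,1)$, with a universal constant.

## 1. Introduction

Let $T_t=e^{-tA}$ be a symmetric Markov semigroup, with carré du champ
$$2\Gamma(x)=A(x^*)x+x^*A(x)-A(x^*x).$$
Meyer's problem asks when $\|\Gamma(x)^{1/2}\|_p$ and $\|A^{1/2}x\|_p$ are comparable, with constants depending only on $p$.

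### Previous results

* Meyer [Me] proved the equivalence for the Ornstein–Uhlenbeck semigroup. Bakry [B1, B2] extended it to commutative *diffusions* with $\Gamma_2\ge0$, and proved an inhomogeneous version for curvature bounded below.
* Beyond diffusions, the equivalence was proved for semigroups with special algebraic structure. Lust-Piquard [LP] treated the discrete cube, deformed Fock spaces and products of abelian groups (see also [DIPV]). Junge, Mei and Parcet [JMP] treated Fourier multipliers on group von Neumann algebras, and Arhancet and Kriegler [AK] treated Schur multipliers. For $p<2$ the original formulation is false. The correct one, given in [JMP], uses a sum of row and column norms.
* For general noncommutative semigroups, Junge and Mei [JM] proved one inequality: for $p\ge2$, the gradient controls $\|A^{1/2}x\|_p$. They assumed $\Gamma_2\ge0$ and a Markov dilation.
* Ouyang, Spector and Stockdale [OSS] used an obstacle problem to prove a dimension-free weak $(1,1)$ bound on $\mathbb R^n$. This was extended to manifolds and local Dirichlet spaces [CJLL], and to graphs [Wa].
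* For $p>2$, Chen, Duong, Li and Yan [CDLY] bounded the Riesz transform on complete manifolds satisfying $|\nabla T_tf|^2\le C_0T_t|\nabla f|^2$.

To our knowledge, it was not known whether $\Gamma_2\ge0$ alone gives $\|\Gamma(x)^{1/2}\|_p\le C_p\|A^{1/2}x\|_p$ for $p>2$, even for finite Markov chains. We prove that it does.

### Setting

Let $M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. A *symmetric sub-Markov semigroup* is a weak\*-continuous semigroup of normal positive maps $T_t$ on $M$ such that $T_t1\le1$ and $\tau(T_t(x)y)=\tau(xT_t(y))$ for $x,y\ge0$. It acts contractively on every $L_p(M)$. On $L_2(M)$ we have $T_t=e^{-tA}$, with $A\ge0$ self-adjoint. The semigroup is *Markov* if each $T_t$ is unital and completely positive.

Put $\mathcal D=\operatorname{dom}A^{1/2}$. Then $\mathcal B=\mathcal D\cap M$ is a $*$-algebra [DL]. A Markov semigroup *has a carré du champ* if the formula for $\Gamma(x)$, read in the sense of forms, defines an element of $L_1(M)$ for each $x\in\mathcal B$. This is what is needed to pose Meyer's problem.

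We use the following standard description of such semigroups. There is a semifinite algebra $(N,\tau)\supset(M,\tau)$, with trace-preserving conditional expectation $E:N\to M$, and a linear map $\delta:\mathcal D\to L_2(N)$ with these properties.

* **(D1)** $\delta(x^*)=(\delta x)^*$, $\ \|\delta x\|_2=\|A^{1/2}x\|_2$, and $\Gamma(x)=E((\delta x)^*\delta x)$.
* **(D2)** $\delta(xy)=(\delta x)y+x\,\delta y$ for $x,y\in\mathcal B$.
* **(D3)** Every $\xi$ in the closed $M$-bimodule $\mathcal H\subset L_2(N)$ generated by $\delta(\mathcal D)$ satisfies
$$\|\xi\|_\infty\le\|E(\xi^*\xi)\|_\infty^{1/2}+\|E(\xi\xi^*)\|_\infty^{1/2}.$$

Here $(\mathcal H,\delta)$ is the derivation of Cipriani and Sauvageot [CS], whose bimodule is normal when there is a carré du champ. The algebra $N$ is Shlyakhtenko's $M$-valued semicircular algebra over $\mathcal H$ [Sh]. In it, $\xi$ acts as a creation operator plus an annihilation operator, which gives (D3). See [Wi] for the construction, which in the tracial case goes back to Junge, Ricard and Shlyakhtenko.

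For $\xi\in\mathcal H$ define
$$[\xi]_p=\max\{\|E(\xi^*\xi)^{1/2}\|_p,\ \|E(\xi\xi^*)^{1/2}\|_p\}\qquad(2\le p<\infty),$$
$$[\xi]_p=\sup\{|\tau(\eta^*\xi)|:\eta\in\mathcal H,\ [\eta]_{p'}\le1\}\qquad(1<p<2).$$
For $p\ge2$ this gives
$$[\delta x]_p=\max\{\|\Gamma(x)^{1/2}\|_p,\ \|\Gamma(x^*)^{1/2}\|_p\}.$$
For $p<2$ it is the row-plus-column norm of [JMP, Theorem A2], written in dual form. Norms are allowed to be infinite, and $0\cdot\infty=0$.

For $K\ge0$, we use the condition $\Gamma_2\ge-K\Gamma$ in its usual integrated form:
$$\Gamma(T_tx)\le e^{2Kt}\,T_t\Gamma(x)\qquad(x=x^*\in\mathcal D,\ t\ge0).\tag{BE$_K$}$$

### Results

**Theorem 1.** *Let $(T_t)$ be a symmetric Markov semigroup with a carré du champ, satisfying* (BE$_K$). *For $1<p<\infty$ and $x\in\mathcal D$,*
$$C_p^{-1}\|(A+K)^{1/2}x\|_p\ \le\ [\delta x]_p+\sqrt K\,\|x\|_p\ \le\ C_p\|(A+K)^{1/2}x\|_p ,$$
*where $C_p$ depends only on $p$. In particular, if $\Gamma_2\ge0$ and $p\ge2$, then*
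$$\|A^{1/2}x\|_p\ \sim_p\ \max\{\|\Gamma(x)^{1/2}\|_p,\ \|\Gamma(x^*)^{1/2}\|_p\}.$$

Let $R_K=\delta(A+K)^{-1/2}$. For $K=0$ this means the partial isometry that satisfies $R_0A^{1/2}=\delta$ and vanishes on $\ker A$. Each $R_K$ is a contraction from $L_2(M)$ to $\mathcal H$, and $R_K\to R_0$ strongly as $K\downarrow0$. Write $d_\lambda(x)=\tau(1_{(\lambda,\infty)}(|x|))$.

**Theorem 2.** *Let $(T_t)$ be any symmetric Markov semigroup with a carré du champ. For $K\ge0$, $\lambda>0$ and $f\in L_1\cap L_2$,*
$$\lambda\, d_\lambda(R_Kf)\le24\|f\|_1 .$$
*Moreover, with a universal constant $C$,*
$$\|R_Kf\|_p\le\frac{C}{p-1}\|f\|_p\quad(1<p\le2),\qquad\quad \|A^{1/2}x\|_p\le Cp\,[\delta x]_p\quad(2\le p<\infty).$$

The last inequality removes both hypotheses from the theorem of [JM]. It also improves the constant $p^{3/2}$ of [JMP] to the optimal order $p$. Without further assumptions, $R_0$ can be unbounded for $p>2$ [CD].

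**Theorem 3.** *Let $e^{-tA}$ be any symmetric sub-Markov semigroup. For $k\in L_\infty(0,\infty)$, put $m_k(0)=0$ and*
$$m_k(z)=\frac1{2\sqrt{\pi z}}\int_0^\infty(1-e^{-tz})\,k(t)\,\frac{dt}{t^{3/2}}\qquad(z>0).$$
*Then $\lambda\,d_\lambda(m_k(A)f)\le C\|k\|_\infty\|f\|_1$ for $f\in L_1\cap L_2$, with $C$ universal. Every bounded holomorphic function on a sector $|\arg z|<\vartheta$, with $\vartheta>\pi/2$, agrees on $(0,\infty)$ with some $m_k$.*

This gives the $H^\infty$ calculus on noncommutative $L_p$ spaces (see [JLX]), together with its endpoint, without using a dilation.

### Method

Theorems 2 and 3 rest on a noncommutative version of the obstacle decomposition of [OSS] and [CJLL]. We construct it by the penalization method of Brezis and Strauss [BS]. For other commutative uses of this decomposition, including functional calculus, see [He, BSD]. Although $\delta$ is not local, it satisfies $e^\perp(\delta v)e^\perp=0$, where $e$ is the support of $v$. That is enough for a weak type bound.

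The main step in Theorem 1 is the upper bound for $p\ge4$. We pair $\Gamma(u)$ with a positive $h\in L_{(p/2)'}$ and use curvature to bound the pairing by a trilinear integral. The exact identity (11) then rewrites this integral as six terms. Each contains at most one gradient in $L_p$. Any other gradient falls on $h$, where Theorem 2 applies. The norm $\Lambda$ of a regularized Riesz transform therefore satisfies $\Lambda^2\le c_p(1+\Lambda)$, as in Cotlar's proof for the Hilbert transform.

Moving a gradient onto a weight in $L_{(p/2)'}$ also occurs in [CDLY], where it is combined with pointwise maximal functions and stopping times. Our argument uses neither. We do not treat their condition with $C_0>1$, and we do not claim optimal growth of $C_p$ in Theorem 1.

## 2. Preliminaries

Put $\mathcal S=L_1(M)\cap M$. It is dense in $L_2\cap L_p$ for $p<\infty$, so it suffices to prove operator bounds on $\mathcal S$.

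We use standard facts from [FK]. Both $d_\lambda$ and $\|\cdot\|_p$ are lower semicontinuous under $L_2$ convergence. For $\lambda,\mu\ge0$ we have $d_{\lambda+\mu}(x+y)\le d_\lambda(x)+d_\mu(y)$. For a projection $e$ we have $d_0(ex),d_0(xe)\le\tau(e)$. Hence
$$d_\lambda(x)\le d_\lambda(e^\perp xe^\perp)+2\tau(e).\tag{1}$$

**Lemma 4.** *Let $\xi\in\mathcal H$. If $p\ge2$, then $[\xi]_p\le\|\xi\|_p\le3[\xi]_p$. If $1<p<2$, then $[\xi]_p\le3\|\xi\|_p$.*

*Proof.* Let $p\ge2$. The first inequality holds because $E$ is contractive on $L_{p/2}$. For the second, put
$$a=E(\xi^*\xi)^{1/2},\qquad b=E(\xi\xi^*)^{1/2},\qquad e=1_{[0,\lambda]}(a),\qquad e'=1_{[0,\lambda]}(b).$$
By (D3), $\|e'\xi e\|_\infty\le2\lambda$. Since $\xi-e'\xi e=(1-e')\xi+e'\xi(1-e)$, we get $d_{2\lambda}(\xi)\le d_\lambda(a)+d_\lambda(b)$. Integrating gives $\|\xi\|_p^p\le2^p(\|a\|_p^p+\|b\|_p^p)$, which suffices. The case $p<2$ follows by Hölder's inequality. ∎

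The next lemma is the usual Markov property of Dirichlet forms.

**Lemma 5.** *Let $e^{-tL}$ be a symmetric sub-Markov semigroup. Let $\varphi:\mathbb R\to\mathbb R$ be nondecreasing and $1$-Lipschitz, with $\varphi(0)=0$. If $v=v^*\in\operatorname{dom}L^{1/2}$, then $\varphi(v)\in\operatorname{dom}L^{1/2}$ and*
$$\|L^{1/2}\varphi(v)\|_2^2\le\langle L^{1/2}\varphi(v),L^{1/2}v\rangle\le\|L^{1/2}v\|_2^2 .$$

*Proof.* Put $\mathcal E_t(x,y)=\langle x,(1-e^{-tL})y\rangle$. Let $p_1,\dots,p_n$ be orthogonal projections of finite trace. The numbers $c_{ij}=\tau(p_ie^{-tL}p_j)=c_{ji}$ and $\kappa_i=\tau(p_i)-\sum_jc_{ij}$ are nonnegative. For real $a_i,b_i$,
$$\mathcal E_t\Big(\sum a_ip_i,\sum b_ip_i\Big)=\frac12\sum_{i,j}c_{ij}(a_i-a_j)(b_i-b_j)+\sum_i\kappa_ia_ib_i .$$
Hence $\mathcal E_t(\varphi(v),\varphi(v))\le\mathcal E_t(\varphi(v),v)\le\mathcal E_t(v,v)$ when $v=\sum a_ip_i$. Spectral approximation extends this to all self-adjoint $v\in L_2$. Divide by $t$ and let $t\downarrow0$. ∎

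**Lemma 6.** *If $0\le v\in\mathcal D$ has support projection $e$, then $e^\perp(\delta v)e^\perp=0$.*

*Proof.* Let $a_n=\min((v-1/n)_+,n)$ and $b_n=\min(nv,1)$. By Lemma 5 both lie in $\mathcal B$. Both are supported in $e$, and $a_n=a_nb_n$. By (D2),
$$e^\perp(\delta a_n)e^\perp=e^\perp\big((\delta a_n)b_n+a_n\,\delta b_n\big)e^\perp=0 .$$
Now $a_n\to v$ in $L_2$, and $(a_n)$ is bounded in $\mathcal D$ by Lemma 5. So $\delta a_n\to\delta v$ weakly. ∎

## 3. The noncommutative obstacle problem

Let $e^{-tA}$ be symmetric and sub-Markov, and let $K>0$. From now on we write
$$B=A+K,\qquad S_t=e^{-tB},\qquad L=B^{1/2}.$$
Then $L\ge\sqrt K$, and $e^{-tL}$ is sub-Markov by subordination.

**Proposition 7.** *Let $0\le f\in L_1\cap L_2$ and $\lambda>0$. There are $g\in L_2$ and $0\le v\in\mathcal D$, with support projection $e$, such that*
$$f=g+Lv,\qquad0\le g\le\lambda,\qquad\tau(g)\le\tau(f),\qquad\lambda\tau(e)\le\tau(f).$$

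*Proof.* We work in the real Hilbert space of self-adjoint elements of $L_2(M)$. Let $\mathcal C=\{y\in L_2:0\le y\le\lambda\}$ and $\beta(s)=\min(s_+,\lambda)$. For self-adjoint $z\in L_2$ and $y\in\mathcal C$,
$$\langle z-\beta(z),\,y-\beta(z)\rangle=\tau\big((z-\lambda)_+(y-\lambda)\big)-\tau(z_-y)\le0.\tag{2}$$
So $z\mapsto\beta(z)$ is the metric projection onto the closed convex set $\mathcal C$. In particular, $z\mapsto z-\beta(z)$ is $1$-Lipschitz. The map
$$v\mapsto(L+n)^{-1}\big(f+nv-\beta(nv)\big)$$
therefore has Lipschitz constant at most $n/(n+\sqrt K)<1$. Its fixed point $v_n\in\mathcal D$ satisfies
$$Lv_n+g_n=f,\qquad g_n=\beta(nv_n)\in\mathcal C.\tag{3}$$

Pair (3) with $\varphi(v_n)$, where $\varphi(s)=\min(s,0)$. Since $g_n\varphi(v_n)=0$, Lemma 5 gives
$$\|L^{1/2}\varphi(v_n)\|_2^2\le\tau(f\varphi(v_n))\le0.$$
Thus $v_n\ge0$.

Next pair (3) with $\min(jv_n,1)$. Lemma 5 gives $\tau(g_n\min(jv_n,1))\le\tau(f)$. Letting $j\to\infty$ yields $\tau(g_n)\le\tau(f)$, and hence $\|g_n\|_2^2\le\lambda\tau(f)$.

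Along a subsequence, $g_n$ converges weakly to some $g\in\mathcal C$. Testing against projections of finite trace shows that $\tau(g)\le\tau(f)$. Also, $v_n$ converges weakly to $v=L^{-1}(f-g)$, so $v\ge0$.

Fix $y\in\mathcal C$. By (2) with $z=nv_n$,
$$\langle L^{-1}(f-g_n),\,y-g_n\rangle\le\tfrac1n\langle g_n,y-g_n\rangle\to0 .$$
The left side is a continuous convex function of $g_n$, so it is weakly lower semicontinuous. Hence $\tau(vy)\le\tau(vg)$.

Take $y=\lambda1_{(1/j,\infty)}(v)$ and let $j\to\infty$. This gives $\lambda\tau(v)\le\tau(vg)<\infty$. So $v\in L_1$ and $\tau(v^{1/2}(\lambda-g)v^{1/2})=0$. It follows that $(\lambda-g)e=0$, and therefore $\lambda\tau(e)=\tau(ge)\le\tau(f)$. ∎

## 4. Weak type estimates

**Proof of Theorem 2.** Let $K>0$ and $f\ge0$, and apply Proposition 7. Then $R_Kf=R_Kg+\delta v$. By Lemma 6,
$$e^\perp(R_Kf)e^\perp=e^\perp(R_Kg)e^\perp .$$
By (1) and Chebyshev's inequality,
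$$d_\lambda(R_Kf)\le\lambda^{-2}\|g\|_2^2+2\tau(e)\le3\|f\|_1/\lambda .$$
A general $f$ is a combination of four positive parts whose $L_1$ norms sum to at most $2\|f\|_1$. This gives the constant $24$. Letting $K\downarrow0$ covers $K=0$.

Marcinkiewicz interpolation with the $L_2$ bound gives $\|R_K\|_{p\to p}\le C/(p-1)$ for $1<p\le3/2$. Complex interpolation extends this to $3/2\le p\le2$.

Finally, (D1) gives, for $f\in\mathcal S$ and $x\in\mathcal D$,
$$\langle f,(A+K)^{1/2}x\rangle=\langle R_Kf,\delta x\rangle+K\langle(A+K)^{-1/2}f,x\rangle,\tag{4}$$
where the last term is absent if $K=0$. Take $K=0$ and $p\ge2$. The bound for $R_0$ on $L_{p'}$ and Lemma 4 give $\|A^{1/2}x\|_p\le Cp[\delta x]_p$. ∎

**Proof of Theorem 3.** Assume $\|k\|_\infty\le1$. Since $m_1=1$ on $(0,\infty)$, we have $|m_k|\le1$.

We first treat $m_k(B)$, with $K>0$ and $f\ge0$. Write $f=g+Lv$ as in Proposition 7. By the spectral theorem and dominated convergence,
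$$m_k(B)Lv=\lim_{\varepsilon\downarrow0}\frac1{2\sqrt\pi}\int_\varepsilon^\infty(v-S_tv)\,k(t)\,\frac{dt}{t^{3/2}}\quad\text{in }L_2 .$$
Since $e^\perp v=0$, it follows that
$$e^\perp\big(m_k(B)Lv\big)e^\perp=-\lim_{\varepsilon\downarrow0}\int_\varepsilon^\infty k(t)\,b_t\,dt,\qquad b_t=\frac{e^\perp(S_tv)e^\perp}{2\sqrt\pi\,t^{3/2}}\ge0 .$$
When $k=1$, these integrals increase to $e^\perp(g-f)e^\perp\le e^\perp ge^\perp$. Hence $\int_0^\infty\|b_t\|_1\,dt\le\|f\|_1$. For every $k$ we therefore have
$$\|e^\perp(m_k(B)Lv)e^\perp\|_1\le\|f\|_1 .$$
By (1),
$$d_{2\lambda}(m_k(B)f)\le2\tau(e)+\lambda^{-2}\|g\|_2^2+\lambda^{-1}\|f\|_1\le4\|f\|_1/\lambda .$$
Splitting into positive parts gives the weak type bound for $m_k(B)$, uniformly in $K$.

The operator $Q=AB^{-1}=1-KB^{-1}$ has norm at most $2$ on every $L_p$. As $K\downarrow0$, $m_k(B)Q\to m_k(A)$ strongly on $L_2$. This proves the bound for $m_k(A)$.

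Now let $m$ be bounded and holomorphic for $|\arg z|<\vartheta$, and put $F(z)=z^{1/2}m(z)$. Fix $\vartheta'\in(\pi/2,\vartheta)$. Cauchy's estimate gives $|F'(z)|\le C|z|^{-1/2}$ for $|\arg z|\le\vartheta'$. So $F'$ is the Laplace transform of
$$\kappa(t)=\frac1{2\pi i}\int_{|\arg z|=\vartheta'}e^{tz}F'(z)\,dz,$$
and $|\kappa(t)|\le Ct^{-1/2}$. Integrating from $0$ gives $F(z)=\int_0^\infty(1-e^{-tz})\kappa(t)\,dt/t$. Thus $m=m_k$ with $k(t)=2\sqrt{\pi t}\,\kappa(t)$. ∎

We write $\Gamma_{\rm Eu}$ for Euler's Gamma function, and set $A^{is}=0$ on $\ker A$.

**Corollary 8.** *For $1<p<\infty$ there are $c_p$ and $\theta_p<\pi/2$ such that every symmetric sub-Markov semigroup $e^{-tA}$ satisfies*
$$\|A^{is}\|_{p\to p}\le c_pe^{\theta_p|s|}\qquad(s\in\mathbb R).$$

*Proof.* For $w=\frac12+is$ and $z>0$,
$$\int_0^\infty(1-e^{-tz})\,t^{-1-w}dt=\frac{\Gamma_{\rm Eu}(1-w)}{w}\,z^w.\tag{5}$$
So $z^{is}=m_k(z)$ with $|k|=|1+2is|(\cosh\pi s)^{1/2}$. By Theorem 3, interpolation and duality,
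$$\|A^{is}\|_{q\to q}\le c_q(1+|s|)e^{\pi|s|/2}\qquad(1<q<\infty).$$
For $p\neq2$, choose $q$ so that $p$ lies strictly between $2$ and $q$, and interpolate with $\|A^{is}\|_{2\to2}\le1$. ∎

## 5. A trilinear estimate

We use Mellin transforms, following Cowling [Co]. Call a family $(X_t)_{t>0}$ in $L_p(N)$ *$p$-admissible with bound $a$* if
$$X_t=\int_{\mathbb R}t^{is}\widehat X(s)\,ds,\qquad\|\widehat X(s)\|_p\le\frac a{1+s^2},$$
for some continuous $\widehat X:\mathbb R\to L_p(N)$. Put
$$\omega_1(z)=z^{1/2}e^{-z},\qquad\omega_2(z)=ze^{-z},\qquad\omega_3(z)=z^{-1/2}(1-e^{-z}),$$
with $\omega_j(0)=0$.

**Lemma 9.** *Let $e^{-tA}$ be symmetric and sub-Markov, and let $1<p<\infty$ and $f\in\mathcal S$. Let $V:L_p(M)\to L_p(N)$ be bounded. Then $V\omega_j(tA)f$ is $p$-admissible with bound $c_p\|V\|\|f\|_p$, for $j=1,2,3$.*

*Proof.* Mellin inversion gives $\omega_j(z)=\int\widehat\omega_j(s)z^{is}ds$. For $j=1,2,3$, the function $2\pi\widehat\omega_j(s)$ equals
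$$\Gamma_{\rm Eu}(\tfrac12-is),\qquad\Gamma_{\rm Eu}(1-is),\qquad\Gamma_{\rm Eu}(\tfrac12-is)/(\tfrac12+is),$$
respectively; the last formula is (5). Thus $|\widehat\omega_j(s)|\le C(1+|s|)^{1/2}e^{-\pi|s|/2}$.

Take $\widehat X(s)=\widehat\omega_j(s)VA^{is}f$ and apply Corollary 8. The map $s\mapsto A^{is}f$ is continuous in $L_p$, because it is continuous in $L_2$ and locally bounded in every $L_q$ with $1<q<\infty$. ∎

**Lemma 10.** *Let $1/p_1+1/p_2+1/p_3=1$, and let $X,Y,Z$ be admissible for these exponents, with bounds $a,b,c$. One of the three may instead be a constant family, whose bound is then its norm. For every $\eta>0$,*
$$\Big|\int_0^\infty\tau(X_tY_tZ_t)\,e^{-\eta(\log t)^2}\,\frac{dt}t\Big|\le2\pi^3abc .$$

*Proof.* We have $\tau(X_tY_tZ_t)=\int t^{i\sigma}W(\sigma)\,d\sigma$, where
$$W(\sigma)=\iint\tau\big(\widehat X(\sigma-s-s')\widehat Y(s)\widehat Z(s')\big)\,ds\,ds'.$$
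If one family is constant, we may assume by cyclicity that it is $Z$. In that case $W(\sigma)=\int\tau(\widehat X(\sigma-s)\widehat Y(s)Z)\,ds$.

In both cases, Hölder's inequality shows that $W$ is integrable and $|W|\le\pi^2abc$. The integral in the statement equals
$$\int W(\sigma)\sqrt{\pi/\eta}\;e^{-\sigma^2/4\eta}\,d\sigma,$$
and this Gaussian has total mass $2\pi$. ∎

## 6. Proof of Theorem 1

For self-adjoint $a,b,c$, write $\{a,b,c\}=\operatorname{Re}\tau(abc)$. This form is symmetric in all three arguments. For self-adjoint $x,z\in\mathcal B$ and $y\in\operatorname{dom}A$, (D1) gives $\tau(zx\,Ay)=\tau(\delta(zx)\,\delta y)$. By (D2), we obtain the integration by parts formula
$$\{x,Ay,z\}=\{\delta x,\delta y,z\}+\{x,\delta y,\delta z\}.\tag{6}$$

Assume first that $K>0$ and $4\le p<\infty$. Put $r=(p/2)'$, so that
$$1<r\le2,\qquad\frac1p+\frac1p+\frac1r=1 .$$
Hypothesis (BE$_K$) reads
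$$\Gamma(S_tx)\le T_t\Gamma(x).\tag{7}$$

Fix $\varepsilon>0$ and let
$$J=(1+\varepsilon B)^{-1}=\int_0^\infty e^{-t}S_{\varepsilon t}\,dt.$$
On every $L_q$, $1\le q\le\infty$, the operator $J$ is a contraction and $Q=AB^{-1}$ has norm at most $2$. Also, $B^{-1/2}=\pi^{-1/2}\int_0^\infty t^{-1/2}S_t\,dt$ has norm at most $K^{-1/2}$. Define
$$U=R_KJ,\qquad\Lambda=\sup\{\|Uf\|_p:f\in\mathcal S,\ \|f\|_p\le1\}.$$
We will bound $\Lambda$ in terms of $p$ alone.

### Step 1: $\Lambda$ is finite

This is the standard reverse Poincaré argument. Let $x=x^*\in\mathcal S$ and $0\le h\in\mathcal S$. For $0\le s\le t$ put
$$a_s=S_sx,\qquad b_s=T_{t-s}h,\qquad\Phi(s)=\{a_s,a_s,b_s\}\ge0.$$
The curves $a_s$ and $b_s$ are bounded in $M$ and continuous in $L_2$. They are continuously differentiable in $L_2$ on $(0,t)$. By (6),
$$\begin{aligned}\Phi'(s)&=-2\{a_s,Aa_s,b_s\}+\{a_s,Ab_s,a_s\}-2K\Phi(s)\\&=-2\{\delta a_s,\delta a_s,b_s\}-2K\Phi(s).\end{aligned}\tag{8}$$
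By (7),
$$\{\delta a_s,\delta a_s,b_s\}=\tau\big(T_{t-s}\Gamma(a_s)\,h\big)\ge\tau\big(\Gamma(S_tx)h\big).$$
Integrating (8) over $(0,t)$ gives
$$2t\,\tau(\Gamma(S_tx)h)\le\Phi(0)\le\|x\|_p^2\|h\|_r.$$
Duality and Lemma 4 now yield $\|\delta S_tx\|_p\le3(2t)^{-1/2}\|x\|_p$. Since
$$Uf=\int_0^\infty e^{-t}\,\delta S_{\varepsilon t}B^{-1/2}f\,dt,$$
we conclude that $\Lambda\le C(\varepsilon K)^{-1/2}<\infty$.

### Step 2: curvature reduces the problem to a trilinear integral

Fix $f=f^*\in\mathcal S$ and $0\le h\in\mathcal S$. Let $u=B^{-1/2}Jf$, so that $\delta u=Uf$. We have $u\in\operatorname{dom}B^{3/2}$ and $Bu=\varepsilon^{-1}B^{-1/2}(f-Jf)$. Hence $u$, $Bu$ and $Au$ belong to $\mathcal B$. Put
$$u_t=S_tu,\qquad x_t=Bu_t,\qquad h_t=T_th .$$
We claim that
$$\tau(\Gamma(u)h)\le4\int_0^\infty\{\delta x_t,\delta u_t,h_t\}\,dt.\tag{9}$$

The integrand is continuous and is $O(e^{-2Kt})$. The function $F(t)=\tau(\Gamma(u_t)h_t)$ is continuous on $[0,\infty)$ and tends to $0$ at infinity. For $s>0$, symmetry of $T_s$ and (7) give
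$$\begin{aligned}F(t)-F(t+s)&=\tau\big([\Gamma(u_t)-T_s\Gamma(u_{t+s})]\,h_t\big)\\&\le\tau\big([\Gamma(u_t)-\Gamma(u_{t+2s})]\,h_t\big)\\&=2\int_t^{t+2s}\{\delta x_\rho,\delta u_\rho,h_t\}\,d\rho .\end{aligned}$$
Divide by $s$ and let $s\downarrow0$. We find that the continuous function
$$t\mapsto F(t)+4\int_0^t\{\delta x_\rho,\delta u_\rho,h_\rho\}\,d\rho$$
has nonnegative lower right Dini derivative everywhere. It is therefore nondecreasing, which proves (9).

### Step 3: an exact identity

Put
$$y_t=Au_t,\qquad w_t=u-u_t,\qquad\ell_t=\int_0^th_s\,ds .$$
For $t>0$, the elements $x_t,y_t,w_t,h_t$ lie in $\mathcal B$, and $u_t,h_t,\ell_t$ lie in $\operatorname{dom}A$. Also $A\ell_t=h-h_t$. Apply (6) with $y$ equal to $u_t$, $\ell_t$ and $h_t$ in turn:
$$\begin{aligned}\{\delta x_t,\delta u_t,h_t\}&=\{x_t,y_t,h_t\}-\{x_t,\delta u_t,\delta h_t\},\\
\{x_t,y_t,h-h_t\}&=\{\delta x_t,y_t,\delta\ell_t\}+\{x_t,\delta y_t,\delta\ell_t\},\\
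\{x_t,\delta w_t,\delta h_t\}&=\{x_t,w_t,Ah_t\}-\{\delta x_t,w_t,\delta h_t\}.\end{aligned}\tag{10}$$
In the first line, write $h_t=h-(h-h_t)$ in the first term on the right, and $\delta u_t=\delta u-\delta w_t$ in the second. The other two lines then give
$$\begin{aligned}\{\delta x_t,\delta u_t,h_t\}={}&\{x_t,y_t,h\}+\{x_t,w_t,Ah_t\}\\&-\{\delta x_t,y_t,\delta\ell_t\}-\{x_t,\delta y_t,\delta\ell_t\}\\&-\{x_t,\delta u,\delta h_t\}-\{\delta x_t,w_t,\delta h_t\}.\end{aligned}\tag{11}$$

### Step 4: estimating the six terms

By Lemma 9, applied to $B$ and to $A$, the following families are admissible. The bounds are given up to a factor depending only on $p$.

| Family | Formula | Exponent | Bound |
|---|---|---|---|
| $t^{1/2}x_t$ | $J\omega_1(tB)f$ | $p$ | $\lVert f\rVert_p$ |
| $t^{1/2}y_t$ | $JQ\omega_1(tB)f$ | $p$ | $\lVert f\rVert_p$ |
| $t^{-1/2}w_t$ | $J\omega_3(tB)f$ | $p$ | $\lVert f\rVert_p$ |
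| $t\,\delta x_t$ | $U\omega_2(tB)f$ | $p$ | $\Lambda\lVert f\rVert_p$ |
| $t\,\delta y_t$ | $UQ\omega_2(tB)f$ | $p$ | $\Lambda\lVert f\rVert_p$ |
| $t\,Ah_t$ | $\omega_2(tA)h$ | $r$ | $\lVert h\rVert_r$ |
| $t^{1/2}\delta h_t$ | $R_0\omega_1(tA)h$ | $r$ | $\lVert h\rVert_r$ |
| $t^{-1/2}\delta\ell_t$ | $R_0\omega_3(tA)h$ | $r$ | $\lVert h\rVert_r$ |

The last two rows use Theorem 2, which applies because $r\le2$. We also have two constant families: $h\in L_r$, and $\delta u\in L_p$ with $\|\delta u\|_p\le\Lambda\|f\|_p$.

Multiply (11) by $t$. In each term on the right, the powers of $t$ listed in the table add up to $1$. Each term is therefore the real part of a trace to which Lemma 10 applies, with exponents $(p,p,r)$. Each has at most one constant factor, and *at most one factor whose bound involves $\Lambda$*. Hence, for every $\eta>0$,
$$\Big|\int_0^\infty\{\delta x_t,\delta u_t,h_t\}\,e^{-\eta(\log t)^2}dt\Big|\le c_p(1+\Lambda)\|f\|_p^2\|h\|_r .$$
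Let $\eta\downarrow0$ by dominated convergence, use (9), and take the supremum over $h$. This gives
$$\|\Gamma(u)\|_{p/2}\le4c_p(1+\Lambda)\|f\|_p^2 .$$

Since $\delta u$ is self-adjoint, Lemma 4 gives $\|Uf\|_p^2\le9\|\Gamma(u)\|_{p/2}$. Splitting a general $f$ into real and imaginary parts, we obtain
$$\Lambda^2\le144\,c_p(1+\Lambda).$$
By Step 1, $\Lambda$ is finite. Therefore $\Lambda\le1+144c_p$, independently of $\varepsilon$ and $K$.

### Step 5: conclusion

Letting $\varepsilon\downarrow0$ gives
$$\|R_Kf\|_p\le C_p\|f\|_p\tag{12}$$
for $p\ge4$ and $K>0$. Interpolation with $L_2$ covers $2\le p\le4$, and Theorem 2 covers $1<p\le2$. If (BE$_0$) holds, then (BE$_K$) holds for every $K>0$. Letting $K\downarrow0$ then gives (12) for $K=0$.

Let $x\in\mathcal D$. We have $\delta x=R_K(A+K)^{1/2}x$ and $\sqrt K\|x\|_p\le\|(A+K)^{1/2}x\|_p$. So (12) and Lemma 4 give the upper bound in Theorem 1.

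For the lower bound, Lemma 4 and the definition of $[\,\cdot\,]_p$ give
$$|\langle R_Kf,\delta x\rangle|\le3\|R_Kf\|_{p'}[\delta x]_p$$
for all $1<p<\infty$. By (4), and by (12) for the exponent $p'$,
$$|\langle f,(A+K)^{1/2}x\rangle|\le\big(3C_{p'}[\delta x]_p+\sqrt K\|x\|_p\big)\|f\|_{p'}\qquad(f\in\mathcal S).$$
Taking the supremum over $f$ completes the proof. ∎

## 7. Three consequences

**Markov chains.** Let $Af(i)=\sum_jq(i,j)(f(i)-f(j))$ be a reversible chain on a countable set, with bounded total jump rates. The curvature condition $CD(0,\infty)$ is equivalent to (BE$_0$). Under this condition, for $2\le p<\infty$,
$$\Big\|\Big(\sum_jq(\cdot,j)\,|f(j)-f(\cdot)|^2\Big)^{1/2}\Big\|_p\sim_p\|A^{1/2}f\|_p .$$
The constants do not depend on the state space, the degrees or the rates.

**Fractional powers.** Suppose $A$ satisfies (BE$_0$), and let $0<\beta<1$. For self-adjoint $x$, the carré du champ of $A^\beta$ is
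$$\Gamma^{(\beta)}(x)=\frac{\beta}{2\Gamma_{\rm Eu}(1-\beta)}\int_0^\infty\big[T_s(x^2)-(T_sx)^2+(x-T_sx)^2\big]\frac{ds}{s^{1+\beta}} .$$
The computation (8), with $K=0$, shows that
$$T_s(x^2)-(T_sx)^2=2\int_0^sT_{s-\rho}\Gamma(T_\rho x)\,d\rho.$$
So (BE$_0$) and the Kadison–Schwarz inequality give $\Gamma^{(\beta)}(T_tx)\le T_t\Gamma^{(\beta)}(x)$. By subordination and the convexity of $\Gamma^{(\beta)}$, the semigroup $e^{-tA^\beta}$ satisfies (BE$_0$).

Theorem 1 thus applies to all fractional Laplacians on complete manifolds with nonnegative Ricci curvature. The constants are independent of the dimension and of $\beta$. The Euclidean case is one of the main examples in [JMP].

**Optimal constants on group algebras.** Let $\psi$ be a conditionally negative length on a discrete group, and let $A\lambda(g)=\psi(g)\lambda(g)$. For $p\ge2$,
$$(Cp)^{-1}\|A^{1/2}x\|_p\le[\delta x]_p\le Cp\,\|A^{1/2}x\|_p .$$
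The left inequality is Theorem 2. The right one is implicit in [JMP, §1]: their Riesz transform is a transferred Hilbert transform followed by a projection that is contractive for the row and column norms.

For $\mathbb Z$ with $\psi(n)=n^2$, both inequalities reduce to the boundedness of the Hilbert transform. So the order $p$ is optimal in both directions over this class. This confirms the linear growth asked about in [JMP, Remark 1.5].
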